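\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cR}{\mathbb{R}}
\newcommand{\ME}{\mathcal{ME}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Blow-up without finite variance]{Blow-up without finite variance\\ in the focusing NLS equation:\\ below, at and beyond the threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

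\begin{document}

\begin{abstract}
We consider the mass-supercritical focusing equation $i\partial_tu+\Delta u+|u|^{p-1}u=0$ on $\cR^N$, for $H^1$ data with no symmetry and no spatial decay. Our first result removes the finite variance hypothesis from the blow-up criterion of Duyckaerts and Roudenko in the whole energy-subcritical range. Their blow-up region above the mass-energy threshold lies in the $H^1$ interior of the set of blow-up data, and infinite-time grow-up occurs neither below nor at the threshold. Below the threshold, this proves the strong conjecture of Holmer and Roudenko for all $0<s_c<1$; it was known for $s_c\le\frac12$, $N\ge2$. Our second result is that negative energy implies finite time blow-up for every $p>1+\frac4N$, including the energy-critical and energy-supercritical powers.
\end{abstract}

\maketitle

\section{Introduction}

We study the focusing nonlinear Schr\"odinger equation
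\begin{equation}\label{NLS}
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad u(0)=u_0\in H^1(\cR^N),
\end{equation}
when the critical index $s_c=\frac N2-\frac2{p-1}$ is positive. The interval of existence is denoted by $(-T_-,T_+)$. The mass and energy
$$
M=\int|u|^2,\qquad E=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}
$$
are conserved. The variance is $V(t)=\int|x|^2|u|^2\in[0,\infty]$. For the Cauchy theory when $s_c\le1$ we refer to \cite{Caz}.

\subsection{Blow-up in the energy-subcritical case}
Let $0<s_c<1$, and let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^p=0$. Set
$$
E_*=E[Q]\Big(\frac{M[Q]}{M[u]}\Big)^{\frac{1-s_c}{s_c}},\qquad \ME=\frac{E[u]}{E_*}.
$$
We are concerned with data such that
\begin{equation}\label{upper}
M[u_0]^{1-s_c}\Big(\int|u_0|^{p+1}\Big)^{s_c}>M[Q]^{1-s_c}\Big(\int Q^{p+1}\Big)^{s_c}.
\end{equation}
If $\ME<1$ and the opposite inequality holds, the solution scatters in both time directions \cite{AN,FXC,Gu}. Under \eqref{upper}, Duyckaerts and Roudenko found a blow-up criterion that allows arbitrarily large energy.

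\begin{theorem}[{\cite[Theorem 1.4, Part 1]{DR}}]\label{T:DR}
Assume $V(0)<\infty$, \eqref{upper}, and
\begin{equation}\label{DRcond}
E-\frac{V_t(0)^2}{32\,V(0)}\le E_*,\qquad V_t(0)\le0 .
\end{equation}
Then $T_+<\infty$.
\end{theorem}

This theorem also holds for $s_c=1$. It was recently reformulated by Hamano \cite{Ha}, again for data of finite variance.

When $V(0)=\infty$, the virial argument of \cite{Gl} is not available. Its localized form gives blow-up for radial data under restrictions on $N$ and $p$ \cite{OT}. For general data satisfying \eqref{upper} and $\ME<1$, it shows that either $T_+<\infty$, or $u$ is unbounded in $H^1$ as $t\to\infty$ \cite{HR,AN,DWZ}. Gustafson and Inui \cite{GI} obtained this alternative at $\ME=1$, apart from the special solution $Q^+$ of \cite{CFR}.

Holmer and Roudenko \cite{HR} conjectured, for the 3d cubic equation with $\ME<1$, that the second possibility never occurs. This was proved by Yang \cite{Y}, and then by Liu and Yang \cite{LY} for $N\ge2$ and $0<s_c\le\frac12$. Their method uses the one-dimensional marginals of $|u|^2$, and it stops at $s_c=\frac12$ (see \cite[Remark 3.3]{LY}). We treat the whole range, as well as the threshold and the region above it.

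\begin{theorem}\label{T:main}
Let $N\ge1$, $0<s_c<1$, and let $u_0\in H^1$ satisfy \eqref{upper}. Assume one of the following:
\begin{itemize}
\item[(a)] $V(0)<\infty$ and \eqref{DRcond} holds;
\item[(b)] $\ME<1$;
\item[(c)] $\ME=1$ and $V(0)=\infty$.
\end{itemize}
Then $T_+<\infty$. In cases {\rm(a)} and {\rm(b)}, $T_+$ is bounded on a neighborhood of $u_0$ in $H^1$.
\end{theorem}

\begin{remark}
If $V(0)=\infty$, the quotient $V_t(0)^2/V(0)$ computed on the ball $|x|<A$ tends to $0$ as $A\to\infty$. So \eqref{DRcond} should then be read as $\ME\le1$. With this reading, Theorem \ref{T:DR} holds for all $H^1$ data when $0<s_c<1$.

Case (b) is new for $\frac12<s_c<1$ and for $N=1$. Case (c), and the stability in case (a), are new for every $s_c$.
\end{remark}

\begin{corollary}\label{C:main}
Let $0<s_c<1$.
\begin{enumerate}
\item If $u_0\in H^1$ satisfies \eqref{upper} and $\ME\le1$, then either $u$ blows up in finite time in both directions, or $u=Q^+$ up to symmetries.
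\item Let $\gamma<0$. Let $v_0=Q$, or let $v_0\in H^1$ have finite variance and satisfy \eqref{upper} and $\ME[v_0]\le1$. Then the solution with data $e^{i\gamma|x|^2}v_0+h$ blows up in finite positive time whenever $\|h\|_{H^1}$ is small enough.
\end{enumerate}
\end{corollary}

The data in (2) include functions with infinite variance and arbitrarily large $\ME$.

\subsection{Blow-up criteria in the mass-supercritical case}
Our second result has no upper restriction on $p$. If $s_c>1$, we call solution any $u\in C(I;H^1\cap L^{p+1})$ that conserves the energy and obeys the local conservation laws \eqref{laws} below. This includes the $H^k$ solutions, $k>N/2$, when $p$ is odd. If $s_c=1$, we let $W=(1+\frac{|x|^2}{N(N-2)})^{-\frac{N-2}2}$.

\begin{theorem}\label{T:neg}
Let $s_c>0$ and $u_0\in H^1$. If $E<0$, then
$$
T_-+T_+\le C_{N,p}\,M^{\frac{1+s_c}{2s_c}}|E|^{-\frac12}.
$$
If $s_c=1$, there is also $E_0\in(0,E[W]]$, depending only on $N$, such that $T_-+T_+\le C_NM$ whenever $E<E_0$ and $\int|u_0|^{p+1}>\int W^{p+1}$.
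\end{theorem}

For $s_c\ge1$, compare with \cite{KM}, where the data are radial or of finite variance, and with \cite{DWZ}, where the blow-up time may be infinite.

\begin{remark}
We do not reach the full analogue of Theorem \ref{T:main} at $s_c=1$. In particular, for $E_0\le E<E[W]$ we do not decide whether nonradial solutions of infinite variance blow up in finite time.
\end{remark}

As in \cite{Y,LY}, we replace $x$ in the virial identity by a bounded vector field that depends on $|u(t)|^2$. For $s_c\le\frac12$ we localize the field of those papers. For $s_c>\frac12$ we construct a different one. Its starting point is the interaction Morawetz field $\frac{x}{|x|^{2s_c}}*|u|^2$ (see \cite{CKSTT} for $s_c=\frac12$). This field weights the kinetic and potential energy densities in the same ratio as the energy does, but with a common factor that depends on $x$. We normalize that factor scale by scale, so that it is at most $1$ everywhere and essentially equal to $1$ where $u$ concentrates. The resulting errors are absorbed by a weighted square function estimate.

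The paper is organized as follows. In Section \ref{S:main} we deduce Theorem \ref{T:main} from a substitute for the virial identity. This substitute is constructed in Section \ref{S:virial}. Theorem \ref{T:neg} is proved in Section \ref{S:criteria}.

\section{Blow-up in the case $0<s_c<1$}\label{S:main}

Throughout the paper, $\beta=\frac4{p-1}$, $d=N-\beta=2s_c$, and
$$
\rho=|u|^2,\quad j=2\im(\bar u\nabla u),\quad e=4|\nabla u|^2,\quad \varpi=\frac{2(p-1)}{p+1}|u|^{p+1},\quad \Pi=\int\varpi .
$$
Thus $8E=\int e-\beta\Pi$. The local conservation laws are
\begin{equation}\label{laws}
\partial_t\rho+\dv j=0,\qquad \partial_tj+\dv(4\re\nabla u\otimes\nabla\bar u)=\nabla(\Delta\rho+\varpi).
\end{equation}
Let $\bv=(v_1,v_2)=(j,\nabla\rho)/\rho$, extended by $0$ where $u=0$. Then $e=\rho|\bv|^2$. For a vector field $Y(x,t)$ which is bounded together with its derivatives,
\begin{equation}\label{virial}
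\frac d{dt}\int Y\cdot j=\int\rho\,\big(\bv\cdot(\nabla Y)\bv+v_1\cdot\partial_tY+v_2\cdot\nabla\dv Y\big)-\int\varpi\dv Y .
\end{equation}
Here $(\nabla Y)\xi=(\xi\cdot\nabla)Y$, and this matrix acts on both components of $\bv$. If $V<\infty$, one also has $\frac12V_{tt}=8E-d\Pi$.

Let $\Pi_*=8E_*/d$. By the Pohozaev identity, \eqref{upper} means $\Pi(0)>\Pi_*$. If $\Pi=\Pi_*$, the sharp Gagliardo--Nirenberg inequality \cite{W} applied to $|u|$ gives $\int\rho|v_2|^2\ge N\Pi_*$. Hence we have the following form of the inequality used in \cite{Ba,DR}:
\begin{equation}\label{banica}
\Pi=\Pi_*\quad\Longrightarrow\quad\int\rho|v_1|^2\le8(E-E_*).
\end{equation}

The next proposition is proved in Section \ref{S:virial}.

\begin{proposition}\label{P:virial}
Let $0<s_c<1$, $K\ge1$ and $0<\delta<1$. There exist $C_K$, independent of $\delta$, and $\kappa\ge1$ with the following property. For each $t_1\ge1$ there is a Lipschitz function $\varphi$ such that
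\begin{equation}\label{phi}
\begin{gathered}
0\le\varphi\le\min(|x|,\kappa t_1)^2,\qquad|\nabla\varphi|^2\le4\varphi,\\
|\varphi-|x|^2|+|\nabla\varphi-2x|\le\delta\quad\text{for }|x|\le1/\delta.
\end{gathered}
\end{equation}
Moreover, let $u$ be a solution on $[0,t_1+1]$ with
$$
K^{-1}\le M\le K,\qquad\|\nabla u_0\|_2\le K,\qquad\int\min(|x|,\kappa t_1)^2|u_0|^2\le t_1^2,
$$
and let $\cV=\int\varphi\rho$. Then there is an absolutely continuous function $J$ on $[0,t_1]$ such that
\begin{gather}
\int_0^{t_1}\|\nabla u\|_2\,dt\le C_Kt_1,\qquad|J-\tfrac12\cV_t|\le\delta t_1\|\nabla u\|_2,\label{close}\\
J_t\le8E-\min(d\Pi,\,8E_*+1)+\delta.\label{Jt}
\end{gather}
\end{proposition}

Since $\cV_t=\int\nabla\varphi\cdot j$, it follows that
\begin{equation}\label{Vbound}
\tfrac14\cV_t^2\le\cV\int\rho|v_1|^2,\qquad 0\le\cV(t)\le y(t):=\cV(0)+2C_K\delta t_1^2+2\int_0^tJ .
\end{equation}

\subsection{Proof of Theorem \ref{T:main}}

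\begin{lemma}\label{L:gap}
Let $u_0\in H^1\setminus\{0\}$ and $\delta_0>0$. There exist $t_1$ and a neighborhood of $u_0$ in $H^1$ such that no solution with data in this neighborhood exists on $[0,t_1+1]$ and satisfies $8E-\min(d\Pi,8E_*+1)\le-2\delta_0$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
Fix $K$ large, then $\delta\le\delta_0$ small, and let $\kappa$ be given by Proposition \ref{P:virial}. By dominated convergence, $\int\min(|x|,\kappa t_1)^2|u_0|^2<\delta^2t_1^2$ for $t_1$ large. This inequality persists near $u_0$. For a solution as in the statement, $\cV(0)\le\delta^2t_1^2$, $J(0)\le3K\delta t_1$ and $J_t\le-\delta_0$. Therefore
$$
0\le y(t_1)\le\big((1+6K+2C_K)\delta-\delta_0\big)t_1^2,
$$
which is false for small $\delta$.
\end{proof}

\noindent\underline{Case (b).} The conditions $E<E_*$ and $\Pi(0)>\Pi_*$ are open. By \eqref{banica} they imply $\Pi(t)>\Pi_*$ for all $t$. So Lemma \ref{L:gap} applies, with $\delta_0$ uniform near $u_0$.

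\medskip
\noindent\underline{Case (a).} By case (b) we may assume $\alpha:=8(E-E_*)\ge0$. Condition \eqref{DRcond} says that $V_t(0)\le0$ and $\frac14V_t(0)^2\ge\alpha V(0)$. For small $t>0$ we have $\frac12V_{tt}<\alpha$. Hence $V_t<0$ and
\begin{equation}\label{strict}
\big(\tfrac14V_t^2-\alpha V\big)_t=V_t\big(\tfrac12V_{tt}-\alpha\big)>0 .
\end{equation}
By continuity of the flow, we may thus move the initial time and assume
$$
V_t(0)<0,\qquad\tfrac14V_t(0)^2-\alpha V(0)=4\delta_1^2,\quad\delta_1>0.
$$
Write $V_0=V(0)$. Fix $K$ large, and $t_1\ge1$ such that $t_1^2>V_0$ and $2\delta_1t_1>V_0+1$. Let $\delta$ be small and $\alpha'=\alpha+2\delta$.

Suppose that a solution with data very close to $u_0$ (depending on $\delta$) exists on $[0,t_1+1]$. From now on, all quantities except $\alpha,\alpha',V_0$ refer to this solution. Proposition \ref{P:virial} applies to it, and $8(E-E_*)+\delta\le\alpha'$. By \eqref{phi}, \eqref{close} and dominated convergence,
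$$
J(0)<0,\qquad J(0)^2-\alpha'y(0)\ge\delta_1^2,\qquad y(0)\le V_0+1 .
$$
Let $t_2\le t_1$ be maximal such that $\Pi>\Pi_*$ on $[0,t_2)$. On this interval $J_t\le\alpha'$. So $(J^2-\alpha'y)_t=2J(J_t-\alpha')\ge0$ as long as $J<0$. Since $y\ge0$, we deduce
\begin{equation}\label{barrier}
J\le-(\alpha'y+\delta_1^2)^{1/2}\quad\text{on }[0,t_2].
\end{equation}
In particular $0\le y(t_2)\le V_0+1-2\delta_1t_2$. Hence $t_2<t_1$ and $\Pi(t_2)=\Pi_*$. The norm $\|\nabla u(t_2)\|_2$ is then bounded in terms of $K$. By \eqref{banica}, \eqref{close} and \eqref{Vbound},
$$
|J(t_2)|\le(\alpha'y(t_2))^{1/2}+C\delta t_1 .
$$
As $y(t_2)\le V_0+1$, this contradicts \eqref{barrier} for small $\delta$. Thus $T_+\le t_1+1$ near $u_0$.

\medskip
\noindent\underline{Case (c).} After scaling, $M=M[Q]$ and $E=E[Q]$. We use two known facts about functions with this mass and energy.
\begin{itemize}
\item If $\Pi$ is close to $\Pi_*$, the function is close to $Q$ in $H^1$, up to phase and translation. If $\Pi=\Pi_*$, it equals $Q$ up to phase and translation. See \cite[Sections 2.1 and 3]{GI}.
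\item A solution satisfying \eqref{upper} and bounded in $H^1$ on $[0,\infty)$ has finite variance \cite[Section 5.2]{GI}.
\end{itemize}
Suppose $T_+=\infty$. By the first fact, $\Pi(t)>\Pi_*$ for all $t$. By Lemma \ref{L:gap}, applied from a late initial time, $\liminf_{t\to\infty}\Pi=\Pi_*$. By the second fact, $\limsup_{t\to\infty}\Pi=\infty$. Given a small $\delta_0>0$, we can therefore find $t_n<\tau_n$ with
$$
\Pi(t_n)\to\Pi_*,\qquad\Pi\le\Pi_*+\delta_0=\Pi(\tau_n)\quad\text{on }[t_n,\tau_n].
$$
The first fact and the continuity of the flow at $Q$ give $\tau_n-t_n\to\infty$.

Let $u_n(t)$ be $u(\tau_n+t)$, translated and multiplied by a phase so that $u_n(0)$ is close to $Q$. Along a subsequence, $u_n(0)\rightharpoonup\tilde u_0$ in $H^1$. The remainder $z_n=u_n(0)-\tilde u_0$ is small in $H^1$ if $\delta_0$ is small. By local compactness and uniqueness, the solution $\tilde u$ with data $\tilde u_0$ exists and is bounded on $(-\infty,0]$, and $u_n(t)\rightharpoonup\tilde u(t)$ there. Moreover $\|u_n(t)-\tilde u(t)\|_2^2\to M-M[\tilde u]$, which is small. By the Gagliardo--Nirenberg inequality, $\Pi[\tilde u(t)]\ge\frac12\Pi_*$ for $t\le0$. So $\tilde u$ neither scatters nor blows up backward in time. By case (b) and the scattering result recalled in the introduction, $\ME[\tilde u]\ge1$.

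By the Brezis--Lieb lemma, $M[\tilde u]=M-\lim M[z_n]$ and $E[\tilde u]=E-\lim E[z_n]$. Also $E[z_n]\ge\frac14\|\nabla z_n\|_2^2$, since $z_n$ is small. Hence $z_n\to0$ in $H^1$. Thus $\tilde u$ has the mass and energy of $Q$ and satisfies \eqref{upper}. By the second fact and time reversal, it has finite variance. Its variance is positive and concave on $(-\infty,0]$, so $V_t(0)\le0$. Case (a) applies to $\tilde u_0$ and shows that $u_n$ blows up forward in time for large $n$. This is a contradiction. \qed

\subsection{Proof of Corollary \ref{C:main}}
Part (1) follows from cases (b) and (c) and time reversal, except when $\ME=1$ and $V(0)<\infty$. In that case it is \cite[Theorem 1.3]{CFR}.

For (2), let $u_0=e^{i\gamma|x|^2}v_0$. The function $\gamma\mapsto E[u_0]$ is a convex quadratic polynomial, with derivative $\frac12V_t(0)$ and minimum $E-V_t(0)^2/(32V(0))$. Assume first that $v_0$ satisfies \eqref{upper}. If $E[u_0]<E_*$, case (b) applies. Otherwise $E[u_0]\ge E[v_0]$, so $V_t(0)\le0$ and case (a) applies.

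If $v_0=Q$, then \eqref{DRcond} holds, $\Pi(0)=\Pi_*$, and $\Pi_t(0)=-2\gamma N(p-1)\Pi_*>0$ (see \cite[Section 2.2]{DR}). By \eqref{strict}, case (a) applies to $u(t)$ for small $t>0$. We conclude by continuity of the flow. \qed

\section{Virial inequalities without finite variance}\label{S:virial}

In Subsections \ref{SS:ext}--\ref{SS:low}, implicit constants depend only on $N$ and $p$.

\subsection{Harmonic extension}\label{SS:ext}
Here the time is fixed and $s_c>0$ is arbitrary. Let $P_r(x)=c_Nr(r^2+|x|^2)^{-\frac{N+1}2}$ be the Poisson kernel. Set
$$
U=P_r*\rho,\qquad\bw=(w_1,w_2)=\frac{P_r*(\rho\bv)}U,\qquad q=U|\bw|^2 .
$$
Thus $w_2=\nabla\log U$. At $r=0$ we put $U=\rho$ and $\bw=\bv$. We write $\nabla$ for the gradient in $x$ and $\bar\nabla$ for the gradient in $(x,r)$. We use the variable $s=-\log r$, and a prime denotes $\partial_s=-r\partial_r$. For a function $h$ of $s$, let
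$$
\hat h(s)=\int_{-\infty}^se^{s_1-s}h(s_1)\,ds_1.
$$
We write $\langle\cdot\rangle$ for the mean with respect to the probability measure $P_r(x-y)\rho(y)\,dy/U$.

Differentiating the kernel gives
\begin{equation}\label{kernel}
|r^n\bar\nabla^nU|\lesssim U,\qquad\vartheta:=1+\frac{U'}U=\Big\langle\frac{(N+1)r^2}{r^2+|x-y|^2}\Big\rangle\in(0,N+1].
\end{equation}
Since $U$ and $U\bw$ are harmonic,
\begin{equation}\label{q}
\Delta_{x,r}q=2U|\bar\nabla\bw|^2,\qquad q\le P_r*e,\qquad|r^n\bar\nabla^nq|\lesssim P_r*e .
\end{equation}
Each $\bw(x,r)$ is an average of means of $\bv$, with respect to $\rho\,dx$, over balls centered at $x$. The centered maximal theorem for Radon measures \cite[Theorem 2.19]{Ma} yields
\begin{equation}\label{max}
\int\rho\sup_r|\bw|^2\,dx\lesssim\int e .
\end{equation}

Let $k=2\sqrt{N+1}$ and $\mathcal W(x,r)=B(x,2kr)\times(r/4,4r)$. Call a positive function \emph{tame} if its values on each $\mathcal W(x,r)$ are comparable to its value at $(x,r)$. Both $U$ and $\vartheta$ are tame. Let $\sigma(x,r)^2$ be the mean of $r^2|\bar\nabla\bw|^2$ over $\mathcal W(x,r)$. Let $\xi$ be the mean of $\bw$ over this set. Interior estimates for the harmonic function $U(\bw-\xi)$ and Poincar\'e's inequality give
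\begin{equation}\label{interior}
|r^n\bar\nabla^n\bw(y,r)|\lesssim\sigma(x,r)\qquad(n\ge1,\ |y-x|\le kr).
\end{equation}
By the semigroup property of $P_r$,
\begin{equation}\label{semigroup}
\int_{B(y,2kr)}U(x,r_1)\,dx\lesssim r^NU(y,r)\qquad(0\le r_1\le r).
\end{equation}

For $\eps_0>0$, we define the set where $u$ concentrates by
$$
\cZ=\{x:\ \sup_rr^\beta U(x,r)>\eps_0\}.
$$

\begin{lemma}\label{L:low}
For a.e.\ $x\notin\cZ$, we have $|u(x)|^{p-1}\lesssim\eps_0^{2/\beta}\int\sigma^2\,ds$.
\end{lemma}

\begin{proof}
We may assume $U(x,r)\to\rho(x)>0$ as $r\to0$. Since $U$ is harmonic,
\begin{equation}\label{Urr}
(\log U)_{rr}\le U_{rr}/U=-\dv w_2-|w_2|^2\lesssim\sigma/r .
\end{equation}
Define $r_1$ by $r_1^\beta\rho(x)=\eps_0\exp(N+1)$. By Taylor's formula at $r_1$ and \eqref{kernel},
$$
N+1\le\log\frac{\rho(x)}{U(x,r_1)}\le N+C\int_0^{r_1}\sigma\,dr\le N+Cr_1\Big(\int\sigma^2ds\Big)^{1/2}.
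$$
This proves the lemma, because $|u|^{p-1}=\rho^{2/\beta}=C\eps_0^{2/\beta}r_1^{-2}$.
\end{proof}

\subsection{A weighted square function estimate}\label{SS:square}
Let $\eps>0$, and let $\nu\ge0$ be small. Define
\begin{gather*}
g=\frac{r^\beta U}\eps,\qquad F=\log(1+g),\qquad f=\frac g{1+g},\qquad\theta=f\vartheta=F'+(1+\beta)f,\\
\lambda=\nu\theta+\nu^{5/2}\theta^2,\qquad\omega=\exp\Big(-\int_{-\infty}^s\lambda\Big),\qquad\omega_\infty=\lim_{s\to+\infty}\omega .
\end{gather*}
Note that $g\lesssim Mr^{-d}/\eps$. The weight $\omega$ is decreasing in $s$, and $\int\lambda\omega\,ds=1-\omega_\infty$. We take $\nu$ so small that $\lambda\le\min(\frac12,2\nu\theta)$. By \eqref{kernel},
\begin{equation}\label{omega}
f\lesssim\hat f\le1,\qquad|r^n\bar\nabla^n\omega|\lesssim\nu\omega\hat f\quad(n\ge1),
\end{equation}
and $f,\hat f,\theta,\omega$ are tame.

We have $\int\omega h'\,ds\ge0$ for $h=F$ and for $h=F-f$, since these functions are nonnegative and vanish at $s=-\infty$. Using $(F-f)'=fF'$, and Jensen's inequality for $\hat f$, we get
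\begin{equation}\label{ftheta}
\int\omega f\,ds\le\int\omega\theta\,ds,\qquad\int\omega\hat f^2\,ds\le\int\omega f^2\,ds\le\int\omega\theta^2\,ds .
\end{equation}
Set
\begin{gather*}
\bG=\int\omega_\infty e\,dx+\nu\iint\rho\,\omega\theta|\bw|^2\,dx\,ds,\qquad\bD=\iint\omega U|r\bar\nabla\bw|^2\,dx\,ds,\\
\|\phi\|_*^2=\int\sup_{0\le r_1\le r}\int U(x,r_1)\,(\omega|\phi|^2)(x,r)\,dx\,ds .
\end{gather*}
By \eqref{max}, $\bG\lesssim\int e$.

\begin{lemma}\label{L:square}
We have
\begin{equation}\label{square}
\bD+\|\sigma\|_*^2+\nu\|\hat f^{1/2}\bw\|_*^2\lesssim\bG .
\end{equation}
Moreover, let $Z(x,r)$ satisfy $\sum_{n\le2}r^n|\nabla^nZ|\le\omega\phi$, where $\phi\,(1+|\bw|+\sigma)$ is bounded in $x$ for each $r$. Then
\begin{equation}\label{pairing}
\int\Big|\int\rho\,(\bv-\bw)\cdot Z\,dx\Big|\,ds\lesssim\bG^{1/2}\|\phi\|_* .
\end{equation}
\end{lemma}

\begin{proof}
Subscripts $r,r_1,r_2$ indicate the height at which a function is evaluated.

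\emph{Step 1.} By tameness, \eqref{semigroup} and Fubini's theorem, $\|\sigma\|_*^2\lesssim\bD$. By \eqref{interior}, $|\bw(x,r)|\le|\bw(y,r)|+C\sigma(x,r)$ for $|x-y|\le r$. Averaging in $y$, we get in the same way, for tame $h\le1$ and $r_1\le r$,
\begin{equation}\label{transfer}
\int U_{r_1}(\omega h|\bw|^2)_r\,dx\lesssim\int(\omega hq)_r\,dx+\int U_{r_1}(\omega\sigma^2)_r\,dx .
\end{equation}
Hence $\|h^{1/2}\bw\|_*^2\lesssim\iint\omega hq+\bD$. Next,
$$
\omega_r|\bw_{r_1}-\bw_r|^2\lesssim\Big(\frac r{r_1}\Big)^{1/2}\log\frac r{r_1}\int_{r_1}^r(\omega\sigma^2)_{r_2}\frac{dr_2}{r_2}.
$$
Since $\frac1r\int_0^{r_2}(r/r_1)^{1/2}\log(r/r_1)\,dr_1\lesssim(r_2/r)^{1/4}$, it follows that
\begin{equation}\label{D1}
\int\frac1r\int_0^r\!\!\int U_{r_1}\omega_r|\bw_{r_1}-\bw_r|^2\,dx\,dr_1\,ds\lesssim\|\sigma\|_*^2\lesssim\bD .
\end{equation}

\emph{Step 2.} We show that
\begin{equation}\label{hardy}
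\iint\omega\hat fq\,dx\,ds\lesssim\iint\rho\,\omega\theta|\bw|^2\,dx\,ds+\bD .
\end{equation}
The left side equals $\int\frac1r\int_0^r\int f_r(\omega q)_{r_1}\,dx\,dr_1\,ds$. Since $\omega_{r_1}\le\omega_r$, it is $\lesssim\iint\omega fq+\bD$ by \eqref{D1} and \eqref{transfer}. For $h=\omega fU$,
$$
h'/h=-\lambda+(1-f)(\vartheta-1-\beta)+\vartheta-1\le-\tfrac12+C\,\mathbf 1_{\{\vartheta>1/2\}}.
$$
Multiply by $h|\bw|^2$ and integrate by parts on $(-\infty,s_1]$. The boundary term has a favorable sign. The Cauchy--Schwarz inequality gives, as $s_1\to\infty$,
$$
\int\omega fq\,ds\lesssim\int\mathbf 1_{\{\vartheta>1/2\}}\,\omega fq\,ds+\int\omega U|\bw'|^2\,ds .
$$
Where $\vartheta>\frac12$ we have $f\le2\theta$. There \eqref{kernel} and the choice of $k$ also give $U\lesssim r^{-N}\int_{B(x,kr)}\rho$. Now \eqref{hardy} follows from Fubini's theorem and \eqref{interior}.

\emph{Step 3.} Let $\zeta\in C_0^\infty(\cR)$ be even, nonincreasing on $[0,\infty)$, and equal to $1$ on $[-1,1]$. Put $\zeta_n=\zeta(s/n)$. By \eqref{q} and Green's formula,
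\begin{multline*}
2\iint\zeta_n\omega U|r\bar\nabla\bw|^2\,dx\,ds\\
=\iint q\,\Big(\zeta_n(\omega''-\omega'+r^2\Delta\omega)+\zeta_n''\omega-\zeta_n'\omega(1+2\lambda)\Big)\,dx\,ds .
\end{multline*}
The first term is $\lesssim\nu\iint\omega\hat fq$, by \eqref{omega}. The second is $O(\frac1n\int e)$. The third is nonpositive for $s<0$. For $s>0$ we use
$$
\limsup_{r\to0}\int\omega q\,dx\le\int\omega_\infty e,
$$
which holds because $\omega$ is monotone and $q\le P_r*e\to e$ in $L^1$. Therefore
$$
\bD\lesssim\int\omega_\infty e+\nu\iint\omega\hat fq .
$$
The case $\nu=0$ shows that $\bD$ is always finite. By \eqref{hardy}, $\bD\lesssim\bG+\nu\bD$. So $\bD\lesssim\bG$, and \eqref{square} follows from Steps 1 and 2.

\emph{Step 4.} Fix $r$, and let $\Phi(r_1)=\int U_{r_1}(\bw_{r_1}-\bw_r)\cdot Z_r\,dx$ for $0\le r_1\le r$. By harmonicity,
$$
\partial_{r_1}^2\Phi=-\int U_{r_1}\big((\bw_{r_1}-\bw_r)\cdot\Delta Z_r-2\nabla\bw_r:\nabla Z_r-\Delta\bw_r\cdot Z_r\big)\,dx .
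$$
Hence
$$
|\Phi(0)|\lesssim\frac1r\int_0^r\big(|\Phi|+r^2|\partial_{r_1}^2\Phi|\big)\,dr_1\lesssim\frac1r\int_0^r\!\!\int U_{r_1}\big(|\bw_{r_1}-\bw_r|+\sigma_r\big)(\omega\phi)_r\,dx\,dr_1 .
$$
Integrate in $s$, and use the Cauchy--Schwarz inequality, \eqref{D1} and \eqref{square}.
\end{proof}

Lemmas \ref{L:low} and \ref{L:square} give the first of the following inequalities. The second is the case $\nu=0$.
\begin{equation}\label{lowpot}
\int_{\cZ^c}\omega_\infty\varpi\lesssim\eps_0^{2/\beta}\,\bG,\qquad\int_{\cZ^c}\varpi\lesssim\eps_0^{2/\beta}\int e .
\end{equation}

\subsection{The case $s_c>\frac12$}\label{SS:high}
Let $\nu>0$, and define
$$
X_s=-\nu\omega r^2\nabla F,\qquad\Gamma(x)=\frac{\nu^2}2\int\omega\theta^2\,ds .
$$
For $R\ge1$ and $0<\eta\le1$, let
$$
\chi=\Big(1+\frac{|x|^2}{R^2}\Big)^{-1/2},\qquad\psi_0=1-(1-\eta)\chi,\qquad X=\int\psi X_s\,ds,
$$
where $\psi=\psi_0$ for $r\le R$ and $\psi=1$ for $r>R$. Thus $\psi\ge\eta$, and $\psi\equiv1$ if $\eta=1$.

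The parameters $\eps_0,\nu,\eps$ will depend only on $N,p,\eta$. We denote by $C_*,c_*$ positive constants depending on $N,p,\eta$ and on an upper bound for $M$. We have $|X_s|\lesssim\nu\omega fr$, $|\nabla X_s|\lesssim\nu\omega f$ and $f\le C_*r^{-d}$. Since $d>1$, we obtain, using \eqref{ftheta},
\begin{equation}\label{Xbound}
\begin{gathered}
\int|X_s|\,ds\le C_*,\qquad\int|\nabla X_s|\,ds\lesssim1,\\
\int_{r>R}|X_s|\,ds\le C_*R^{1-d},\qquad\int_{r>R}\hat f\,ds\le\frac{C_*}R .
\end{gathered}
\end{equation}

\begin{proposition}\label{P:high}
Let $s_c>\frac12$. Choose $\eps_0$ and $\nu$ small, and then $\eps$ small. Then $\int X\cdot j$ is locally Lipschitz in $t$, and
\begin{multline*}
\frac d{dt}\int X\cdot j\le\int\psi_0(e-\beta\varpi)-\eta\Big(\frac12\bG+\int\Gamma\varpi\Big)\\
+(1-\eta)\frac{C_*}R\int\chi\,(e+\varpi+\rho).
\end{multline*}
\end{proposition}

\begin{proof}
We apply \eqref{virial} to $\int_{-\infty}^{s_1}\psi X_s\,ds$ and let $s_1\to\infty$. This is legitimate, because the estimates below show that all the integrals in $s$ converge absolutely, with a bound $C_*\int(e+\varpi+\rho)$.

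We have $|\nabla^n\psi|\lesssim(1-\eta)\chi R^{-n}$ and $|\nabla\rho|\le e+\rho$. By \eqref{Xbound}, the terms in which $\psi$ is differentiated are bounded by the last term in the statement. So is the cost of replacing $\psi$ by $\psi_0$ in the main terms below.

\emph{Step 1: the matrix $L=\nabla X_s$.} Let $b=-r\nabla F$ and $H=-r^2\nabla^2F$. Then
$$
L=\nu\omega H+\nu\,b\otimes r\nabla\omega.
$$
With $z=\frac{(N+1)r(x-y)}{r^2+|x-y|^2}$, differentiating the kernel gives $b=f\langle z\rangle$ and
$$
H=\theta I-\frac{N+3}{N+1}f\langle z\otimes z\rangle+b\otimes b\le\theta I-\frac2{N+1}\,b\otimes b .
$$
By \eqref{omega} and Young's inequality,
\begin{gather}
\xi\cdot L\xi\le(\nu\omega\theta+C\nu^3\omega\hat f^2)|\xi|^2,\label{Lupper}\\
\tr L\ge\nu\omega(\tr H-|b|^2)-C\nu^3\omega\hat f^2.\label{Llower}
\end{gather}
Since $U$ is harmonic, $\tr H-|b|^2=fr^2U_{rr}/U$. Substituting $U=\eps r^{-\beta}g$, we find
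\begin{equation}\label{trace}
\tr H-|b|^2=\frac{fr^2U_{rr}}U=\beta\theta+F''+(1+\beta)F'+(F')^2 .
\end{equation}

\emph{Step 2: the potential energy.} For a.e.\ $x$ the function $U(x,\cdot)$ is bounded, so $F$ and its derivatives decay exponentially as $s\to\pm\infty$. We integrate \eqref{trace} by parts. Using $\omega'=-\lambda\omega$, $\lambda\ge\nu\theta$ and $F'+(1+\beta)F=\theta+(1+\beta)(F-f)$, we get
\begin{equation}\label{traceint}
\int\omega(\tr H-|b|^2)\,ds\ge\beta\int\omega\theta\,ds+\nu\int\omega\theta(\theta+F-f)\,ds .
\end{equation}
Now $\nu\int\omega\theta\,ds=1-\omega_\infty-\nu^{5/2}\int\omega\theta^2\,ds$. So by \eqref{Llower} and \eqref{ftheta}, for small $\nu$,
$$
\int\tr L\,ds\ge\beta(1-\omega_\infty)+\Gamma+\nu^2\int\omega\theta(F-f)\,ds .
$$
If $x\in\cZ$, then $F$ exceeds $\log(\eps_0/\eps)$ at some scale. Since $\theta\ge\max(F',0)$ and $F-f\ge(F-1)_+$, the last term is at least $\frac12\nu^2\omega_\infty(\log(\eps_0/\eps)-1)^2$. We choose $\eps$ so small that this is at least $\beta\omega_\infty$, and that $\log(\eps_0/\eps)\ge1/\nu$. Hence
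$$
\int\tr L\,ds\ge\beta+\Gamma-\beta\omega_\infty\mathbf 1_{\cZ^c}.
$$
By \eqref{lowpot}, for small $\eps_0$,
\begin{equation}\label{potpart}
-\int\psi_0\varpi\int\tr L\,ds\,dx\le-\beta\int\psi_0\varpi-\eta\int\Gamma\varpi+\frac\eta4\bG .
\end{equation}

\emph{Step 3: the kinetic energy.} Define $\mathbf R=(R_1,R_2)$ by
$$
R_1=\partial_tX_s+Lw_1,\qquad R_2=\nabla\dv X_s+Lw_2.
$$
With $\mathbf y=\bv-\bw$, the remaining integrand in \eqref{virial} is $\rho\psi$ times
\begin{equation}\label{split}
\bv\cdot L\bv+v_1\cdot\partial_tX_s+v_2\cdot\nabla\dv X_s=\mathbf y\cdot L\mathbf y+\mathbf y\cdot(\mathbf R+L^T\bw)+\bw\cdot\mathbf R .
\end{equation}
Let $\tau=\hat h$, where $h=f(|\bw|+\sigma)$. Jensen's inequality, the monotonicity of $\omega$ and \eqref{square} give
\begin{equation}\label{tau}
\|\tau\|_*\lesssim\|h\|_*\lesssim\nu^{-1/2}\bG^{1/2}.
\end{equation}
The continuity equation reads $\partial_tU=-\dv(Uw_1)$. With \eqref{interior}, it implies
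$$
\partial_tF+w_1\cdot\nabla F=-f\dv w_1,\qquad|r^{n+1}\nabla^n\partial_t\omega|\lesssim\nu\omega\tau\quad(n\ge0).
$$
Therefore
\begin{align*}
R_1&=\nu\omega r^2\big((\nabla w_1)^T\nabla F+\nabla(f\dv w_1)\big)-\nu r^2(\partial_t\omega+w_1\cdot\nabla\omega)\nabla F\\
&=O\big(\nu\omega f\sigma+\nu^2\omega f(|\bw|+\tau)\big).
\end{align*}
Next, $\nabla F=fw_2$, $\nabla f=f(1-f)w_2$ and $r|w_2|\lesssim1$. Collecting the terms in which neither $w_2$ nor $\omega$ is differentiated, we find
$$
R_2=-2\nu\omega r^2f(1-f)^2|w_2|^2w_2+O\big(\nu\omega f\sigma+\nu^2\omega f|\bw|\big).
$$
The first term has a favorable sign in $\bw\cdot\mathbf R$. Thus
$$
\bw\cdot\mathbf R\le C\nu\omega f|\bw|\sigma+C\nu^2\omega f|\bw|(|\bw|+\tau).
$$
We use \eqref{Lupper} and $|\mathbf y|^2=|\bv|^2-|\bw|^2-2\mathbf y\cdot\bw$. Then \eqref{split} is at most
\begin{multline*}
(\nu\omega\theta+C\nu^3\omega\hat f^2)|\bv|^2-\nu\omega\theta|\bw|^2+\mathbf y\cdot Z\\
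+C\nu\omega\hat f|\bw|\sigma+C\nu^2\omega\hat f|\bw|(|\bw|+\tau),
\end{multline*}
where $Z=\mathbf R+L^T\bw-2\nu\omega\theta\bw$.

Multiply by $\rho\psi$ and integrate. By \eqref{square} and \eqref{tau}, the second line contributes $O(\nu^{1/2}\bG)$. By \eqref{kernel}, \eqref{interior} and the bounds on $\omega$,
$$
\sum_{n\le2}r^n|\nabla^n(\psi Z)|\lesssim\nu\omega f(|\bw|+\sigma+\tau).
$$
For fixed $r$, the functions $f|\bw|^2$, $f\sigma^2$ and $\tau$ are bounded in $x$, since $f\le g$ and $q\le P_r*e$. So \eqref{pairing} applies, and $\mathbf y\cdot Z$ also contributes $O(\nu^{1/2}\bG)$. Finally, by \eqref{ftheta},
$$
\int(\nu\omega\theta+C\nu^3\omega\hat f^2)\,ds\le\int\lambda\omega\,ds=1-\omega_\infty .
$$
As $\psi,\psi_0\ge\eta$, the kinetic part is at most $\int\psi_0e-\eta\bG+C\nu^{1/2}\bG$. We take $C\nu^{1/2}\le\eta/4$ and add \eqref{potpart}.
\end{proof}

\begin{lemma}\label{L:gain}
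Let $\frac12<s_c<1$, and let $\eps_0$ be small. Then
$$
\int\Gamma\varpi\ge c_*\Pi^{3/4}-C_*(1+|E|).
$$
\end{lemma}

\begin{proof}
Let $x\in\cZ$, and pick $r_1$ with $r_1^\beta U(x,r_1)>\eps_0$. There $F\ge1/\nu$, so $\omega\le\exp(-\nu F)\le\frac12$. Hence $\int_{r\ge r_1}\omega\theta\,ds\ge\frac1{4\nu}$. For $C_*$ large, the scales $r\ge C_*$ account for at most half of this amount. By the Cauchy--Schwarz inequality, $\Gamma(x)\ge c_*/\log(C_*/r_1)$.

By H\"older's inequality, $r^\beta U\lesssim r^{\beta-\frac{2N}{p+1}}\Pi^{\frac2{p+1}}$. The power of $r$ is positive because $s_c<1$. Thus $\Gamma\ge c_*/\log(2+\Pi)$ on $\cZ$. By \eqref{lowpot},
$$
\int_{\cZ^c}\varpi\le\frac1{2\beta}\int e=\frac12\Pi+\frac4\beta E,
$$
and the lemma follows.
\end{proof}

\subsection{The case $s_c\le\frac12$}\label{SS:low}
Here we use the one-dimensional multiplier introduced by Yang \cite{Y}. The following statement is contained in \cite[Lemmas 2.1--2.3]{LY} and their proofs.

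\begin{lemma}\label{L:yang}
Let $m\ge0$, $m\not\equiv0$, with $\sqrt m\in H^1(\cR)$. Put
$$
\Phi(z)=\int_{-\infty}^zm,\qquad m^*(z)=\sup_{\pm,\,h>0}\frac2{h^2}\int_0^h(h-y)\,m(z\pm y)\,dy .
$$
For $\mu>0$, let $G_\mu$ be the $L^2$ projection of $\Phi/\mu$ onto $\{G\in\Phi/\mu+L^2:\partial_zG\le1\}$.
\begin{enumerate}
\item We have $0\le G_\mu\le\|m\|_1/\mu$ and $G_\mu=\Phi/\mu+\partial_zD_\mu$, where $0\le D_\mu\in C^1_c$ and $\{D_\mu>0\}=\{m^*>\mu\}$. On this set $\partial_zG_\mu=1$. Outside it, $\partial_zG_\mu=m/\mu\le1$ a.e.
\item Let $\Lambda=\log(\mu_1/\mu_0)>1$ and $G=\frac1\Lambda\int_{\mu_0}^{\mu_1}G_\mu\frac{d\mu}\mu$. Then $\partial_zG\in H^1$, with norm bounded in terms of $\mu_0,\mu_1,\|\sqrt m\|_{H^1}$, and
$$
\int|\partial_z^2G\,\partial_zm|\le\frac C\Lambda\int|\partial_z\sqrt m|^2 .
$$
\end{enumerate}
\end{lemma}

Fix a coordinate $z=x_l$. Let $m$ and $n$ be the integrals of $\rho$ and $j_l$ over the other coordinates. Then $\partial_t\Phi=-n\in C_tL^2_z$ and $\int|\partial_z\sqrt m|^2\le\int e$. To localize the multiplier, we need a weighted form of the monotonicity used in \cite{Y}: for bounded Lipschitz $\psi\ge0$ and a.e.\ $t$,
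\begin{equation}\label{monotone}
\int\psi\,n\,\partial_tG_\mu\,dz\le\frac M\mu\|\partial_z\psi\|_\infty\int e .
\end{equation}

To prove it, note that projections are contractions, so $G_\mu$ is locally Lipschitz in $t$ for the $L^2$ norm. The supports of $D_\mu(t)$ are bounded, locally uniformly in $t$. Hence $D_\mu$ is differentiable in $H^1(\cR)$ for a.e.\ $t$. Since $D_\mu\ge0$, we have $\partial_tD_\mu=0$ on $\{D_\mu=0\}$, and so $\partial_tG_\mu=-n/\mu$ a.e.\ on that set.

On each component $I$ of $\{D_\mu>0\}$, the function $\partial_tG_\mu$ is constant, and $\int_I\partial_z\partial_tD_\mu=0$. So $\partial_tG_\mu$ is the mean of $-n/\mu$ over $I$. The contribution of $I$ to \eqref{monotone} is therefore
$$
-\frac1{\mu|I|}\int_In\int_I\psi n\le\frac{\|\partial_z\psi\|_\infty}\mu\Big(\int_I|n|\Big)^2 .
$$
Summing over $I$ and using $\|n\|_1^2\le M\int e$ gives \eqref{monotone}.

Now let $0<\eta\le1$. By \eqref{lowpot} we can choose $\eps_0$ so that $N\int_{\cZ^c}\varpi\le\frac\eta2\int e$. If $x\in\cZ$, a dyadic decomposition of $P_r$ shows that $\int_{B(x,r)}\rho\gtrsim\eps_0r^d$ for some $r$. Necessarily $r^d\lesssim M/\eps_0$. Since $d\le1$, we get
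$$
m^*(x_l)\gtrsim\eps_0r^{d-1}\ge c_*.
$$
We choose $\mu_1$ below this lower bound for $m^*$, and then $\Lambda$ large. Let $G^l$ be the resulting function $G$. Then $0\le G^l\le C_*$ and $0\le\partial_zG^l\le1$. Also $\partial_zG^l(x_l)=1$ for $x\in\cZ$.

After mollification, \eqref{virial} applies to the field $X=(G^l(x_l,t))_l$. By Lemma \ref{L:yang} and \eqref{monotone} with $\psi=1$,
\begin{equation}\label{low1}
\frac d{dt}\int X\cdot j\le(1+\eta)\int e-N\Pi=\frac{8N}\beta E-\Big(\frac d\beta-\eta\Big)\int e .
\end{equation}
To localize, let
\begin{gather*}
a_1(z)=R^2\Big(\sqrt{1+z^2/R^2}-1\Big),\qquad\psi=1-\partial_z^2a_1\in[0,1],\\
Y_l=\big(\partial_za_1+\psi G^l\big)(x_l).
\end{gather*}
Then $\partial_lY_l=1-\psi(1-\partial_zG^l)+O(C_*/R)$ and $\partial_l^2Y_l=\psi\,\partial_z^2G^l+O(C_*/R)$. The same argument gives
\begin{equation}\label{low2}
\frac d{dt}\int Y\cdot j\le(1+\eta)\int e-N\Pi+\frac{C_*}R\int(e+\varpi+\rho).
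\end{equation}

\subsection{Proof of Proposition \ref{P:virial}}
Constants $C_K,c_K$ depend only on $N,p,K$. The constants $C_*,c_*$ may also depend on $\eta$. Note that $|E|+E_*\le C_K$.

\emph{Step 1: an a priori bound.} Let $J_0=\int X\cdot j$, where $\eta=1$ if $d>1$, and $\eta=\min(1,\frac d{2\beta})$ if $d\le1$. By Proposition \ref{P:high} and Lemma \ref{L:gain}, or by \eqref{low1},
$$
|J_0|\le C_K\|\nabla u\|_2,\qquad\partial_tJ_0\le C_K-c_K\|\nabla u\|_2^{3/2}.
$$
Thus $\partial_tJ_0\le C_K-c_K|J_0|^{3/2}$. Since $J_0$ stays finite on $[t_1,t_1+1]$, comparison with this ordinary differential equation gives $J_0(t_1)\ge-C_K$. Integrating on $[0,t_1]$, we obtain $\int_0^{t_1}\|\nabla u\|_2\,dt\le C_Kt_1$.

Put $A=\kappa t_1$ and $R=\sqrt\kappa\,t_1$. By the continuity equation, $(\int\min(|x|,A)^2\rho)^{1/2}$ grows at rate at most $2\|\nabla u\|_2$. Hence
\begin{equation}\label{moment}
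\int\min(|x|,A)^2\rho\le C_Kt_1^2\quad\text{on }[0,t_1].
\end{equation}

We now take $\eta$ small, and then $\kappa$ large, depending on $\delta$ and $K$. If $d\le1$, let $a=\sum_la_1(x_l)$, and let $Y$ be as in \eqref{low2}. If $d>1$, let
$$
a=R^2(\chi^{-1}-1),\qquad Y=(1-2\eta)\nabla a+X .
$$
In both cases $|\nabla a|^2\le2a\le|x|^2$ and $|\nabla a|\le\sqrt NR$. Define $\varphi=\min(2a,A^2)$ and $J=\int Y\cdot j$. Then \eqref{phi} holds for large $\kappa$.

\emph{Step 2: proof of \eqref{close}.} It suffices to show that $\|Y-\frac12\nabla\varphi\|_{L^2(\rho)}\le\frac12\delta t_1$. First, $\nabla a=\frac12\nabla\varphi$ for $|x|<A$. So by \eqref{moment},
$$
\|\nabla a-\tfrac12\nabla\varphi\|_{L^2(\rho)}\le C_K\kappa^{-1/2}t_1.
$$
If $d\le1$, then $|Y-\nabla a|\le C_*\min(|x|/R,1)$, and we conclude by \eqref{moment}. If $d>1$, then by \eqref{Xbound}
$$
|Y-\nabla a|\le2\eta\min(|x|,R)+\eta\int_{r\le R}|X_s|\,ds+C_*\min(|x|/R,1)+C_*R^{1-d}.
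$$
Only the second term needs comment. We have $|X_s|\lesssim\nu\omega f\,\langle\min(|x-y|,r)\rangle$, and $P_r(x-y)$ decreases with $|x-y|$. Chebyshev's integral inequality and $\nu\int\omega f\,ds\le1$ yield
$$
\int_{r\le R}|X_s|\,ds\lesssim\frac1M\int\min(|x-y|,R)\,\rho(y)\,dy .
$$
By \eqref{moment}, this function has norm at most $C_Kt_1$ in $L^2(\rho)$, independently of $\eta$. This proves \eqref{close}.

\emph{Step 3: proof of \eqref{Jt}.} If $d\le1$, then \eqref{low2} with $C_*/R\le\eta$ gives
$$
J_t\le8E-(1-C_K\eta)\,d\Pi+C_K\eta,
$$
which implies \eqref{Jt}.

Let $d>1$ and $\eta\le\frac{d-1}{3N}$. We have $\nabla^2a\le\chi I$, $\Delta a=(N-1)\chi+\chi^3$ and $|\Delta^2a|\lesssim R^{-2}$. Apply \eqref{virial} to $(1-2\eta)\nabla a$ and add Proposition \ref{P:high}, with $C_*/R\le\eta$. The coefficient of $e$ is at most $(1-2\eta)\chi+\psi_0+\eta\chi=1$. The coefficient of $-\varpi$, apart from $\eta\Gamma$, is at least
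$$
(1-2\eta)\Delta a+\beta\psi_0-\eta\chi\ge\beta+\chi(d-1+\chi^2-3N\eta)\ge\beta+(d-3N\eta)\chi^3 .
$$
Hence
$$
J_t\le8E-(d-3N\eta)\int\chi^3\varpi-\eta\int\Gamma\varpi+C_K\eta .
$$
By Lemma \ref{L:gain}, there is $\Pi_1$, independent of $\kappa$ and $t_1$, such that $\eta\int\Gamma\varpi\ge8E_*+1$ whenever $\Pi\ge\Pi_1$. This gives \eqref{Jt} at such times.

If $\Pi\le\Pi_1$, then $\|u\|_{H^1}\le C_*$. By \eqref{moment}, $\int(1-\chi^3)\rho\le C_K/\kappa$. Since $s_c<1$, the H\"older and Sobolev inequalities give $\int(1-\chi^3)\varpi\le\eta$ for large $\kappa$. Again \eqref{Jt} follows. \qed

\section{Blow-up criteria}\label{S:criteria}

In this section we prove Theorem \ref{T:neg}. By scaling we assume $M=1$. By a Galilean transformation, which does not increase the energy, we assume $\int j=0$. All constants now depend only on $N$ and $p$.

\subsection{Negative energy}
Let $J_0=\int X\cdot j$, with $\eta$ as in Step 1 of the preceding proof. We show that, if $E<0$,
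\begin{equation}\label{riccati}
\partial_tJ_0\le-c|E|-cJ_0^2 .
\end{equation}
Then $\arctan(J_0/|E|^{1/2})$ decreases at rate at least $c|E|^{1/2}$. So $T_-+T_+\le C|E|^{-1/2}$, as required.

If $d\le1$, \eqref{riccati} follows from \eqref{low1} and $J_0^2\lesssim\int e$. If $d>1$, Proposition \ref{P:high} gives
\begin{equation}\label{J0}
\partial_tJ_0\le8E-\tfrac12\bG,
\end{equation}
and it remains to prove that
\begin{equation}\label{J0G}
|J_0|\lesssim\bG^{1/2}.
\end{equation}
Write $J_0=\iint\rho\,(v_1-w_1)\cdot X_s+\iint\rho\,w_1\cdot X_s$. By \eqref{pairing}, the first term is $\lesssim\bG^{1/2}\|fr\|_*$. Moreover $\|fr\|_*^2\lesssim\int\min(1,r^{-2d})\,r^2\,ds<\infty$. In the second term, the scales $r\le1$ contribute $\lesssim\|\hat f^{1/2}\bw\|_*\lesssim\bG^{1/2}$.

For $r\ge1$ we have $\omega\gtrsim1$ and $|X_s|\lesssim r^{1-d}$. Let $h(r)=\int U|w_1|^2\,dx$. As in \eqref{q}, $h_{rr}=2\int U|\bar\nabla w_1|^2\,dx$. Rescaling $x$ by $r$ and using $q\le P_r*e$, we see that $h(r)\to|\int j|^2/M=0$ as $r\to\infty$. Thus
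$$
h(r)=\int_r^\infty(r_1-r)\,h_{rr}(r_1)\,dr_1\lesssim\bD\qquad(r\ge1).
$$
As in \eqref{transfer}, $\int\rho|w_1|^2\,dx\lesssim h(r)+\int\rho\sigma^2\,dx$. Since $d>1$, the scales $r\ge1$ contribute $\lesssim\bD^{1/2}+\|\sigma\|_*$. This proves \eqref{J0G}.

\subsection{Small positive energy in the energy-critical case}
Let $s_c=1$, so that $\beta=N-2$. Assume $E<E[W]$ and $\int|u_0|^{p+1}>\int W^{p+1}$. By the sharp Sobolev inequality, the second condition persists in time, and $\int e\gtrsim1$. We claim that $\bG\ge c_0$ at all times, where $c_0>0$ depends only on $N$.

If $\omega_\infty\ge\frac12$ a.e., then $\bG\ge\frac12\int e$ and the claim holds. Otherwise there is a point $x$ at which \eqref{traceint} holds and $\int\omega\theta\,ds\ge\frac1{4\nu}$. At this point, \eqref{traceint}, \eqref{trace}, \eqref{Urr} and \eqref{ftheta} give
$$
\int\omega\theta\,ds\lesssim\int\omega f\,r\sigma\,ds\le\Big(\int\omega\theta\,ds\Big)^{1/2}\Big(\int\omega g\,r^2\sigma^2\,ds\Big)^{1/2}.
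$$
Now $\eps gr^2=r^NU$, and $\int\omega r^NU\sigma^2\,ds\lesssim\bD$ by the definition of $\sigma$. Hence $\bG\gtrsim\bD\gtrsim1$, which proves the claim.

Let $E_0=\min(c_0/64,E[W])$. If $E<E_0$, then \eqref{J0} and \eqref{J0G} give $\partial_tJ_0\le-c_0/8-cJ_0^2$. Therefore $T_-+T_+\le C$. Undoing the scaling completes the proof of Theorem \ref{T:neg}. \qed

\begin{thebibliography}{99}

\bibitem{AN} T. Akahori and H. Nawa, \emph{Blowup and scattering problems for the nonlinear Schr\"odinger equations}, Kyoto J. Math. 53 (2013).

\bibitem{Ba} V. Banica, \emph{Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004).

\bibitem{CFR} L. Campos, L. G. Farah and S. Roudenko, \emph{Threshold solutions for the nonlinear Schr\"odinger equation}, arXiv:2010.14434.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.

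\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\cR^3$}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{DWZ} D. Du, Y. Wu and K. Zhang, \emph{On blow-up criterion for the nonlinear Schr\"odinger equation}, arXiv:1309.6782.

\bibitem{DR} T. Duyckaerts and S. Roudenko, \emph{Going beyond the threshold: scattering and blow-up in the focusing NLS equation}, Comm. Math. Phys. 334 (2015), arXiv:1409.4821.

\bibitem{FXC} D. Fang, J. Xie and T. Cazenave, \emph{Scattering for the focusing energy-subcritical nonlinear Schr\"odinger equation}, Sci. China Math. 54 (2011).

\bibitem{Gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977).

\bibitem{Gu} C. Guevara, \emph{Global behavior of finite energy solutions to the $d$-dimensional focusing nonlinear Schr\"odinger equation}, Appl. Math. Res. Express (2014).

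\bibitem{GI} S. Gustafson and T. Inui, \emph{Blow-up or grow-up for the threshold solutions to the nonlinear Schr\"odinger equation}, arXiv:2209.04767.

\bibitem{Ha} M. Hamano, \emph{Scattering and blow-up solutions to nonlinear Schr\"odinger equation beyond the threshold}, arXiv:2606.15731.

\bibitem{HR} J. Holmer and S. Roudenko, \emph{Divergence of infinite-variance nonradial solutions to the 3D NLS equation}, Comm. Partial Differential Equations 35 (2010).

\bibitem{KM} C. E. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).

\bibitem{LY} B. Liu and B. Yang, \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, arXiv:2612.14554.

\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

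\bibitem{OT} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations 92 (1991).

\bibitem{W} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).

\bibitem{Y} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.

\end{thebibliography}

\end{document}
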